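\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\W}{\mathcal W}
\newcommand{\T}{\mathbf T}
\newcommand{\fp}{\circledast}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Stab}{Stab}

\begin{document}
\title{Elementary embeddings in free $\Q$-groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the standard embedding of a non abelian free $\Q$-group in one of larger rank is elementary. Thus all non abelian free $\Q$-groups have the same first-order theory, which solves Tarski's problem for Baumslag's free groups with unique roots. The embedding stays elementary when arbitrary properties of marked finitely generated subgroups are added to the language, a statement which fails for ordinary free groups.
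\end{abstract}

\section{Introduction}

Around 1945, Tarski asked whether first-order logic can tell apart two non abelian free groups. It cannot, by the work of Sela \cite{Sel6} and of Kharlampovich and Myasnikov \cite{KM06}. Write $\F_n$ for the free group of rank $n$.

\begin{thm}[\cite{Sel6,KM06}]\label{Sela}
For $2\le m\le n$, the group $\F_m$ is an elementary subgroup of $\F_n$.
\end{thm}

Sela extended his analysis to torsion-free hyperbolic groups \cite{Sel7}. Perin \cite{Per} described their elementary subgroups by means of towers, and obtained the converse of Theorem \ref{Sela}.

A \emph{$\Q$-group} is a group in which every element has a unique $k$-th root for each $k\ge1$. The free $\Q$-groups $\F_n^\Q$ were introduced by Baumslag \cite{Bau}, and are the basic examples in the theory of exponential groups of Myasnikov and Remeslennikov \cite{MR}. Kharlampovich and Myasnikov showed that equations over them are decidable \cite{KM98}, and Jaikin-Zapirain that they are residually torsion-free nilpotent \cite{Jai}.

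To our knowledge, Tarski's question has remained open for these groups. The results on free and hyperbolic groups do not apply to them. They do not even have the universal theory of a free group, since $x^2y^2z^2=1$ has non commuting solutions in them. They are increasing unions of hyperbolic groups, but the chains are not elementary. Our main result is

\begin{thm}\label{Main}
For all cardinals $2\le m\le n$, the standard embedding $\F_m^\Q\hookrightarrow\F_n^\Q$ is elementary. In particular, all non abelian free $\Q$-groups are elementarily equivalent.
\end{thm}

We prove more. Let $\mathcal L^+$ be the language of groups together with a predicate for every property of a tuple which depends only on the marked group that it generates. Examples are ``$x\in\langle y_1,\dots,y_k\rangle$'' and ``$\langle y_1,\dots,y_k\rangle$ is free of rank $k$''.

\begin{thm}\label{MainPlus}
The embeddings of Theorem \ref{Main} are elementary in the language $\mathcal L^+$.
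\end{thm}

This is false for ordinary free groups: the sentence $\exists y_1\exists y_2\forall x\;x\in\langle y_1,y_2\rangle$ separates $\F_2$ from $\F_3$. Our argument neither uses nor reproves Theorem \ref{Sela}. It does not address the decidability of the common theory, or the analogue of Perin's converse.

Here is the idea of the proof. In a back-and-forth argument, one would like to answer each new element by a new free generator, but $\F_2^\Q$ seems to have none to spare. To create some, we fix $\Gamma=\F_2$ and work with \emph{admissible} subgroups. These contain $\Gamma$ and are closed under roots, with one exception: only finitely many conjugacy classes of maximal cyclic subgroups of $\Gamma$ are given their roots. The \emph{size} of such a subgroup counts both its generators and these classes. If $w_1,\dots,w_N\in\Gamma$ come from many different classes, then
$$z=w_1^{1/2}w_2^{1/2}\cdots w_N^{1/2}$$
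is a free generator of every admissible subgroup of small size which contains it. It plays the role of the small cancellation words of Merzlyakov \cite{Mer}.

Two uniform statements are needed to exploit this. Proposition \ref{PropA} says that boundedly many elements lie in an admissible subgroup of bounded size. The danger is that taking roots elsewhere might force more and more roots of elements of $\Gamma$.

Proposition \ref{PropB} is a uniform version of Takahasi's theorem on algebraic extensions \cite{Tak,MVW}. Given an admissible subgroup $C$, it provides a single subgroup of bounded size which, up to boundedly many roots, contains the non free part of every extension of $C$ of bounded size. It has the function that the bound on rigid solutions \cite{Sel3} has in Sela's work. The back-and-forth argument is then in the spirit of those used for almost free groups \cite{EM}.

Sections \ref{LogicSec} and \ref{PrelimSec} contain preliminaries on logic and on $\Q$-groups. Section \ref{MainSec} proves Theorem \ref{MainPlus} assuming the two propositions, which are proved in Sections \ref{RootsSec} and \ref{OverlapSec}.

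\section{Elementary embeddings}\label{LogicSec}

We refer to \cite{CK} for model theory. An embedding is \emph{elementary} if it preserves the truth of all first-order formulas with parameters in its domain. The language $\mathcal L^+$ has a $k$-ary predicate for each set of normal subgroups of $\F_k$. The predicate holds of a tuple if the group of relations of the tuple belongs to that set. Isomorphisms between subgroups preserve all these predicates.

We write ${}^*G$ for the ultrapower of $G$ by a fixed non principal ultrafilter on $\mathbb N$. Ultraproducts of subsets or of maps are called \emph{internal}. We use two standard facts.
\begin{itemize}
\item \emph{Saturation.} Countably many internal conditions on countably many variables can be satisfied simultaneously if every finite subfamily can.
\item \emph{Back-and-forth.} Suppose that each member of a family of partial isomorphisms can be extended, within the family, to any given element on either side. Then all its members preserve all formulas.
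\end{itemize}

\section{Some preliminary results on $\Q$-groups}\label{PrelimSec}

\subsection{Completions}

Let $X$ be a torsion-free group whose maximal abelian subgroups are malnormal, and are cyclic or isomorphic to $\Q$. Choose some pairwise non conjugate cyclic maximal abelian subgroups $\langle w\rangle$, and \emph{extend} them: amalgamate to $X$, along each $\langle w\rangle$, a copy $w^\Q$ of $\Q$. Call the result $X^+$.

The Bass-Serre tree \cite{Ser} of $X^+$ has \emph{inner} vertices, stabilized by conjugates of $X$, and \emph{outer} vertices, stabilized by conjugates of the $w^\Q$. A non trivial element fixes at most one edge at an inner vertex. Hence it fixes no segment of length $3$.

The group $X^+$ is of the same kind as $X$ \cite{MR}. Up to conjugacy, its maximal abelian subgroups are the $w^\Q$, the unextended ones of $X$, and hyperbolic cyclic groups. No two conjugacy classes of maximal abelian subgroups of $X$ are fused.

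A \emph{completion} of $X$ is the union of a finite or infinite sequence of such steps. A homomorphism from $X$ to a $\Q$-group extends uniquely to any completion. If all cyclic maximal abelian subgroups are eventually extended, we get the universal $\Q$-group $X^\Q$ over $X$ \cite{Bau,MR}. It contains every completion.

\begin{rmk}\label{Order}
An extension can be made as soon as its edge group is present, so the order of the steps is irrelevant. In particular, a free product of completions is a completion of the free product. Conversely, let $Y$ be a completion of $X_1*X_2$, and let $Y_i$ be the closure of $X_i$ under taking roots in $Y$. Then $Y$ is a completion of $Y_1*Y_2$ in which no subgroup of a factor is extended.
\end{rmk}

\begin{lemma}\label{Kurosh}
Let $Y$ be a completion of $X$. Suppose that $K\le Y$ contains each conjugate of an added group $w^\Q$ that it meets non trivially. Then $K$ is a completion of the free product of a free group and of groups $K\cap gXg^{-1}$, one for each double coset $KgX$, among which is $K\cap X$.
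\end{lemma}

\begin{proof}
Consider one step $X_i\le X_{i+1}$, and the action of $K\cap X_{i+1}$ on its tree. An outer vertex with non trivial stabilizer has its whole stabilizer in $K$, so it is a leaf of the quotient graph. All edges not adjacent to such vertices have trivial stabilizer. Thus $K\cap X_{i+1}$ is the free product of a free group and of groups $(K\cap gX_ig^{-1})^+$, one of which has $g=1$. Use induction and pass to the union.
\end{proof}

Put $\beta(H)=\dim_\Q\Hom(H,\Q)$. This is additive under free products, is unchanged by completion, and does not increase when roots are adjoined inside a larger group.

\begin{lemma}\label{Hopf}
A non trivial subgroup $H$ of $\F_n^\Q$ has $\beta(H)\ge1$, and a non abelian one has $\beta(H)\ge2$. Any $n$ elements which generate $\F_n^\Q$ as a $\Q$-group generate it freely.
\end{lemma}

\begin{proof}
The group $\F_n^\Q$ is residually torsion-free nilpotent \cite[Theorem 1.1]{Jai}. So its maps to the free nilpotent $\Q$-groups of rank $n$ separate points. A non trivial (respectively non abelian) nilpotent $\Q$-group has abelianization of dimension at least $1$ (respectively $2$), which gives the first claim. A surjective endomorphism of $\F_n^\Q$ induces automorphisms of these finite-dimensional quotients, so it is injective.
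\end{proof}

\subsection{Frozen elements and full subgroups}

From now on $\Gamma=\F_2$ and $G=(\Gamma*F)^\Q$, where $F$ is a free group of finite rank, possibly trivial. Let $\W$ contain one generator for each conjugacy class of maximal cyclic subgroups of $\Gamma$. Its elements are called \emph{types}, and there are infinitely many of them. For $S\subseteq\W$, let $\Gamma_S$ be obtained from $\Gamma$ by extending $\langle w\rangle$ for all $w\in S$.

Put $G_1=\Gamma_\W*F$. It acts on the tree $T_1$ of the amalgam $\Gamma_\W$ with one loop added at the vertex $\Gamma$ for each generator of $F$; these loops have trivial groups. Let $G_{\ell+1}$ be obtained from $G_\ell$ by extending all cyclic maximal abelian subgroups, that is, those which are hyperbolic in $T_\ell$. Let $T_{\ell+1}$ be its tree. Then $G=\bigcup G_\ell$.

The \emph{forest of level $\ell$} is the $G$-forest $\T_\ell$ with components $gT_\ell$, for $g\in G/G_\ell$. These components are the inner vertices of $\T_{\ell+1}$. We write $H_p$ for the stabilizer in $H$ of a component or vertex $p$.

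\begin{defi}[frozen, full]
A non trivial element of $G$ is \emph{frozen of type $w$} if it is conjugate into $w^\Q$, where $w\in\W$. The other non trivial elements are \emph{non frozen}. A subgroup is \emph{full} if it contains all roots of its non frozen elements. We write $\cl(X)$ for the smallest full subgroup containing $X$. For $R\subseteq\W$, we write $\cl_R(X)$ for the smallest one which is also closed under roots of frozen elements with type in $R$.
\end{defi}

Let $H\le G$. We use the following terms.
\begin{itemize}
\item The \emph{core} of $H$ in $\T_\ell$ is the union of the axes of hyperbolic elements of the groups $H_p$, over all components $p$.
\item A \emph{free edge} is an edge of the core with trivial stabilizer in $H$.
\item An edge is \emph{complete} if $H$ contains the stabilizer of its outer vertex.
\item An \emph{island} is a component of the subforest of vertices and edges with non trivial stabilizer in $H$. Its stabilizer is an \emph{island group}. Island groups of level $1$ are called \emph{clusters}.
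\end{itemize}
A subgroup of $G_\ell$ is a free product of island groups of level $\ell$ and a free group. For a full subgroup, every core edge of level at least $2$ is free or complete. The \emph{height} of a full subgroup is the least $\ell\ge1$ above which it has no free edge.

\begin{lemma}\label{Plus}
Suppose that $H\le G_\ell$ contains the centralizer in $G_\ell$ of each of its non frozen elements. Then $\cl(H)$ is a completion of $H$, has height at most $\ell$, and $\cl(H)\cap G_\ell=H$.
\end{lemma}

\begin{proof}
Let $H^+$ be obtained by extending the maximal abelian subgroups of $H$ which are hyperbolic in $T_\ell$. Its tree maps locally injectively to $T_{\ell+1}$. So $H^+\le G_{\ell+1}$ and $H^+\cap G_\ell=H$. It suffices to check that $H^+$ satisfies the hypothesis at level $\ell+1$, and this is clear for elliptic elements.

Let $v\in G_{\ell+1}$ be hyperbolic with $v^k\in H^+$. After conjugating in $H^+$, its axis contains the vertex $p$ stabilized by $G_\ell$. The stabilizers of the outer vertices of the axis generate a group $N\le H^+$, which is normalized by $v$ and contains an element sending $p$ to $vp$. So $Nv$ contains some $g\in G_\ell$. Also $N$ contains an element $w$ which is hyperbolic in $T_\ell$, and by malnormality $g$ does not exchange the ends of its axis. For large $j$, the element $gw^j\in Nv$ is therefore hyperbolic in $T_\ell$, hence non frozen. Its $k$-th power lies in $H^+\cap G_\ell=H$. Thus $gw^j\in H$ and $v\in H^+$.
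\end{proof}

The lemma applies with $\ell=1$ to $\Gamma_S$ and to $\Gamma_S*F$, since a root of a hyperbolic element preserves its axis.

\begin{rmk}\label{Full}
Let $K$ be full. Lemmas \ref{Kurosh} and \ref{Plus} give the following.
\begin{enumerate}
\item $K$ is a completion of a free product of clusters and a free group, in which only non frozen subgroups are extended. We call this a \emph{Kurosh decomposition}. It is obtained level by level, and at each stage the root closure in $K$ of a factor is full.
\item If $K$ has height at most $\ell$, then the components $p$ of $\T_\ell$ with $K_p\neq1$ form one $K$-orbit, and $K=\cl(K_p)$ for each of them.
\item The intersection of two full subgroups of height at most $\ell$ has height at most $\ell$, because an edge which is complete for both is complete for the intersection.
\end{enumerate}
\end{rmk}

\subsection{Admissible subgroups}

\begin{defi}[block, admissible subgroup]
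A subgroup $K\le G$ with $\beta(K)<\infty$ is a \emph{block} if the following hold.
\begin{itemize}
\item Every conjugate of $\Gamma$ which meets $K$ in a non abelian subgroup is contained in $K$. These \emph{copies of $\Gamma$} are all conjugate in $K$.
\item If $M\le G$ is maximal abelian, then $K\cap M$ is trivial, equals $M$, or lies in a copy of $\Gamma$.
\item The set $S(K)$ of types $w$ such that $gw^\Q g^{-1}\le K$ for a copy $g\Gamma g^{-1}$ is finite.
\end{itemize}
Its \emph{size} is $\beta(K)+|S(K)|$. A block is \emph{admissible} if it contains $\Gamma$, and its \emph{rank} is then $\rk K=\beta(K)-2$.
\end{defi}

A block is full. An island of level $1$ either contains the vertex of a copy of $\Gamma$, or is the star of one outer vertex. So each cluster is a conjugate of $\Gamma_{S(K)}$ or a maximal abelian subgroup of $G$. Let $R(K)$ be the set of types of the frozen maximal abelian subgroups contained in $K$. Its cardinality is at most the size of $K$.

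Let $P(S,n)=\cl(\Gamma_S*\F_n)\le(\Gamma*\F_n)^\Q$. A tuple $z\in G^n$ defines a homomorphism $P(S,n)\to G$ fixing $\Gamma$. If this is an isomorphism onto an admissible subgroup, we call $z$ a \emph{basis over $S$} and denote the image by $P(S,z)$. By its Kurosh decomposition, every admissible $K$ has a basis over $S(K)$. For any such basis $z$,
\begin{equation}\label{Span}
K\le\cl_{R(K)}(\Gamma,z),\qquad\text{and}\qquad \cl_R(K)=K\ \text{ for all } R\subseteq S(K).
\end{equation}

\begin{defi}[free factor]
Let $B$ be a block, or $B=G$. We write $B=B_0\fp B_1$ if $B$ is a completion of $B_0*B_1$ in which no subgroup of a factor is extended, and each copy of $\Gamma$ in $B$ is conjugate in $B$ into a factor. We then call $B_0$ a \emph{free factor} of $B$.
\end{defi}

The operation $\fp$ is associative by Remark \ref{Order}. Free factors are malnormal and closed under roots in $B$. So a proper free factor of a block is a block, with smaller $\beta$ and smaller size.

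\begin{lemma}\label{Inter}
If $C\le B$ is a block and $B_0$ is a free factor of $B$, then $C\cap B_0$ is a free factor of $C$.
\end{lemma}

\begin{proof}
The groups added to $B_0*B_1$ meet no copy of $\Gamma$ in $B$, so $C$ contains those of their conjugates that it meets. Apply Lemma \ref{Kurosh}, then the Kurosh theorem in $B_0*B_1$, then Remark \ref{Order}.
\end{proof}

Let $K$ be a block, and consider the quotient graphs of its cores. Cut them at the vertices which have a non trivial group or valence at least $3$, and at one vertex of each remaining circle. The free edges then form segments, whose lifts are the \emph{free arcs} of $K$.

A core edge which is neither free nor complete is a \emph{tail}. Tails occur only at level $1$. An \emph{arc} is a free arc or a tail. Every axis in the core is a concatenation of whole arcs and of complete edges.

\begin{lemma}\label{Arcs}
The number of orbits of arcs of a block, over all levels, is bounded in terms of its size. So is the number of orbits of core edges of level $1$ with non trivial stabilizer.
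\end{lemma}

\begin{proof}
In the quotient of the core in one component, collapse the islands. The resulting graph has no leaf with trivial group. If it splits the group into $k\ge2$ factors, counting loops, then it has at most $3(k-1)$ free arcs. If $k=1$, it is a point or a circle. The Kurosh decomposition has at most $\beta(K)$ factors by Lemma \ref{Hopf}, so there are at most $4\beta(K)$ orbits of free arcs.

At the outer vertex of a tail, exactly one neighbour is fixed by a copy of $\Gamma$, and the others have cyclic stabilizer. Each of the others which lies in the core is an end of a free arc. This bounds the number of orbits of tails. Finally, the orbits of complete edges of level $1$ correspond to $S(K)$ and to the abelian clusters.
\end{proof}

\section{Elementary embeddings in free $\Q$-groups}\label{MainSec}

\subsection{Two uniform bounds}

The proofs of the next two results occupy Sections \ref{RootsSec} and \ref{OverlapSec}.

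\begin{prop}\label{PropA}
For every $n$ there is a number $f(n)$ with the following property. Let $S\subseteq\W$ be finite and let $z\in G^n$. Either $z$ is a basis over $S$, or $\Gamma_S$ and $z$ lie in an admissible subgroup $K$ with $\rk K<n$ and $|S(K)|\le|S|+f(n)$.
\end{prop}

Together with \eqref{Span}, this shows that boundedly many elements and boundedly many blocks of bounded size lie in an admissible subgroup of bounded size.

\begin{prop}\label{PropB}
For every $r$ there is $r'$ with the following property. Every admissible $C$ of size at most $r$ lies in an admissible $C^+$ of size at most $r'$, such that every admissible $B\ge C$ of size at most $r$ has a free factor $B_0$ with
$$C\le B_0\le\cl_R(C^+)\qquad\text{for some $R$ with $|R|\le r'$.}$$
\end{prop}

\subsection{Generic elements}

The groups $G(S)=\cl(\Gamma_S*F)$, for finite $S$, exhaust $G$. Each admissible subgroup lies in one of them.

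\begin{lemma}\label{Generic}
Given $r$ and a finite set $S$, there is $z\in G$ such that every admissible $K\ni z$ of size at most $r$ splits as $K=K_0\fp z^\Q$ with $K\cap G(S)\le K_0$.
\end{lemma}

\begin{proof}
Take distinct types $w_1,\dots,w_N\notin S$, with $N$ large in terms of $r$, and put $z=w_1^{1/2}\cdots w_N^{1/2}$. Its axis in $T_1$ lies in the core of $K$ and has edges of all these types. By Lemma \ref{Arcs}, there is an $i$ for which its edges of type $w_i$ have trivial stabilizer in $K$. Their outer vertices then have trivial stabilizer too.

Let $X=G(S)^+$ be obtained by extending all types outside $S$, and let $o$ be the vertex of its tree fixed by $G(S)$. The segment $[o,zo]$ has exactly two edges of type $w_i$. Their common outer vertex has the same stabilizer as the corresponding vertex of $T_1$, so this stabilizer meets $K$ trivially. The two edges therefore lie in different orbits of $K\cap X$.

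Thus the loop $z$ crosses some edge with trivial group exactly once. It follows that $K\cap X=K'*\langle z\rangle$ with $K_o\le K'$. Since $G$ is a completion of $X$ in which only non frozen subgroups are extended, Lemma \ref{Kurosh} and Remark \ref{Order} conclude the proof.
\end{proof}

\subsection{Closed chains}

We now work in ${}^*G$. Types are elements of ${}^*\W$, all constructions are taken coordinatewise, and ``finite'' keeps its usual meaning. A subgroup is \emph{small} if it is an ultraproduct of admissible subgroups of uniformly bounded size. All the results above apply to small subgroups.

Following \cite{DV}, call a small subgroup \emph{compressed} if no small overgroup has smaller rank. Every small subgroup lies in a compressed one.

Let $C$ be compressed, with basis $c$ of length $n$. For a finite set $R$ of types, let $C[R]$ be the image of the map $P(S(C)\cup R,n)\to{}^*G$ given by $c$. If $R\supseteq R(C)$, the second alternative of Proposition \ref{PropA} would give a small overgroup of $C$ of smaller rank. So $c$ is a basis of $C[R]$, and $\cl_R(C)\le C[R]$.

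\begin{defi}[closed chain]
A chain $C_0\le C_1\le\cdots$ of compressed subgroups is \emph{closed} if for all $i$ and $r$ there is $j$ such that the following holds.
\begin{itemize}
\item[$(*)_{i,r,j}$] Every small $K\ge C_i$ of size at most $r$ has a free factor which contains $C_i$ and lies in $C_j[R]$, for some $R$ with $|R|\le j$.
\end{itemize}
An \emph{isomorphism} of closed chains is a compatible sequence of internal isomorphisms $C_i\to C_i'$ which fix ${}^*\Gamma$ pointwise.
\end{defi}

Given small subgroups $A_0,A_1,\dots$, there is a closed chain with $A_i\le C_i$. Indeed, let $C_{i+1}$ be a compressed subgroup containing $C_i$, $A_{i+1}$, and the groups given by Proposition \ref{PropB} for $C_0,\dots,C_i$ and extensions of size at most $i$.

Let $G'=(\Gamma*F')^\Q$ be a second group of the same form as $G$.

\begin{prop}\label{Extend}
Let $f$ be an isomorphism from a closed chain $(C_i)$ of ${}^*G$ to a closed chain $(C_i')$ of ${}^*G'$. Let $(B_i)$ be a closed chain of ${}^*G$ with $C_i\le B_i$. Then $f$ extends to an isomorphism from $(B_i)$ to a closed chain of ${}^*G'$.
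\end{prop}

\begin{proof}
We look for compatible internal embeddings of the $B_i$ which extend $f$. Their images should be small and compressed, and should satisfy all the conditions $(*)$ that the $B_i$ satisfy. These are countably many internal conditions on the images of bases. By saturation, it suffices to fix $m$ and to find an embedding $g$ of $B_m$ which satisfies the conditions involving only $B_0,\dots,B_m$. Let $c_k$ be a basis of $C_k$.

\medskip\noindent\textbf{1. Adding free generators to $(C_i)$.} Choose a tuple $z$, of least possible length $n$, such that $B_m\le\cl_R(C_k,z)$ for some $k$ and some finite $R$. We claim that $(c_k,z)$ is a basis over $R$, for all large $k$ and all $R$ large enough in terms of $k$.

If not, Proposition \ref{PropA} and \eqref{Span} give a small $K$ containing $C_k$ and $B_m$, with $\rk K<\rk C_k+n$. As the chain is closed, $K=K_0\fp K_1$ with $C_k\le K_0\le C_j[R']$. As $C_k$ is compressed, $K_1$ is a free $\Q$-group of rank less than $n$. A basis of $K_1$ could then replace $z$, a contradiction.

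The small groups $D_{k,R}=P(R,(c_k,z))$ form a directed family. Its union $D$ contains $B_m$, and contains every $B_i[R]$ with $i\le m$.

\medskip\noindent\textbf{2. Adding free generators to $(C_i')$.} By Lemma \ref{Generic} and saturation, we can choose $z_1',\dots,z_n'$ successively with the following property. For every $k$, every small $K$ containing $C_k'$ and $z'$ splits as $K_0\fp Z'$, where $C_k'\le K_0$ and $Z'$ is the free $\Q$-group on $z'$.

Such a $K$ has rank at least $\rk C_k'+n$. By Proposition \ref{PropA}, the tuple $(f(c_k),z')$ is thus a basis of a small group $D'_{k,R}$ for all large $R$. Let $D'$ be the union of these groups. Sending $z$ to $z'$ extends $f$ to an isomorphism $g:D\to D'$, which is internal on each $D_{k,R}$.

Whether a subgroup of an admissible group is admissible, its size, and its free factors can all be read inside that group. So $g$ preserves these notions.

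\medskip\noindent\textbf{3. Checking the conditions.} Let $i\le m$, and let $K'\ge g(B_i)$ be small. Choose $D'_{k,R}\ge g(B_i)$, and a small $L$ containing $K'$ and $D'_{k,R}$. Write $L=L_0\fp Z'$ as in Step 2. Since $(C_i')$ is closed, $L_0$ has a free factor $A$ with $C_k'\le A\le D'$.

The free factor $A\fp Z'$ of $L$ lies in $D'$. It contains $D'_{k,R}$, because it is closed under roots in $L$. By Lemma \ref{Inter}, its intersection with $K'$ is a free factor $K_0'$ of $K'$, and $g(B_i)\le K_0'\le D'$.

Now $g^{-1}(K_0')$ is a small overgroup of $B_i$, with rank and size at most those of $K'$. Hence $\rk K'\ge\rk B_i$, so $g(B_i)$ is compressed. Applying $(*)_{i,r,j}$ to $g^{-1}(K'_0)$ and transporting the result by $g$ gives the same condition for the images.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorems \ref{Main} and \ref{MainPlus}]
Suppose first that $n$ is finite, and put $G'=\F_m^\Q\le G=\F_n^\Q$. Every element lies in a small subgroup. So Proposition \ref{Extend}, applied in both directions, shows that the isomorphisms of closed chains form a back-and-forth family between ${}^*G'$ and ${}^*G$. They preserve the predicates of $\mathcal L^+$, hence all $\mathcal L^+$-formulas.

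A tuple $x$ of $G'$ lies in the first term of a closed chain $(C_i)$ of ${}^*G'$. If $K\ge C_i$ is small in ${}^*G$, then $K\cap{}^*G'$ is a free factor of $K$ by Lemma \ref{Inter}. It follows that the $C_i$ are compressed in ${}^*G$, and that the chain is closed there. The identity of $(C_i)$ therefore belongs to the family. So $x$ satisfies the same formulas in $G'$ and in $G$.

Free $\Q$-groups of infinite rank are directed unions of those of finite rank, along embeddings which we now know to be elementary. The general case follows from the elementary chain theorem.
\end{proof}

\section{Bounding the number of frozen roots}\label{RootsSec}

This section proves Proposition \ref{PropA}. For any full subgroup $K$, let $S(K)$ be the set of types of the edges in the level $1$ cores of its clusters. This agrees with the earlier definition for blocks, and it increases with $K$. Every non abelian cluster of $K$ lies in a conjugate of $\Gamma_{S(K)}$.

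\subsection{Systems of generators}

\begin{defi}[plain subgroup, system]
A full subgroup $K$ with $\beta(K)<\infty$ is \emph{plain over $S$} if all its clusters are abelian, except possibly for one conjugacy class, which consists of conjugates of $\Gamma_S$.

A \emph{system over $S$} in $G_\ell$ is a finite list of subgroups of $G_\ell$. Each is either abelian, of \emph{weight} $1$, or has the form $K\cap G_\ell$ with $K=\cl(K\cap G_\ell)$ plain over $S$, of weight $\beta(K)$. At most one member may have a non abelian cluster. If one does, the system is \emph{based}. The weight of a system is the sum of the weights of its members.
\end{defi}

If $H$ is generated by a system of weight $n$, then $\beta(H)\le n$. When the system is based, we conjugate so that $\Gamma_S\le H$.

We describe the action of $H$ on $T_\ell$ by folding \cite{Sta,Dun,KWM}. Split the members of the system into hyperbolic cyclic groups and island groups. For $\ell\ge2$, the latter are abelian or of the form $X^+$, where $X$ is conjugate to a possible member of a system in $G_{\ell-1}$. Start from a graph of groups for the free product of all these, with trivial groups on the connecting paths, and fold its map to $T_\ell$.

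A fold either passes elements across an edge, or identifies two edges. It adds a new generator to a vertex group only if it lowers the first Betti number $b_1$ of the graph, and it then adds just one. In the limit we get a graph of groups for $H$ with the following property.
\begin{itemize}
\item[$(\dagger)$] The vertex groups are generated from \emph{seeds} by passing elements across edges. The seeds are the original island groups and some elements, and $b_1$ plus their total weight is at most $n$.
\end{itemize}
In particular, each island group of $H$ is generated by a system of weight at most $n$.

\begin{lemma}\label{Untwist}
Let $\ell\ge2$. Suppose that $H\le G_\ell$ is generated by a system over $S$ and has no free edge in $T_\ell$. After conjugation, there is $H_1\le G_{\ell-1}$ with $\cl(H_1)=\cl(H)$ and $\beta(H_1)\le\beta(H)$, which is generated by a system over $S$ of no larger weight.

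Moreover, let $E$ be a $\Q$-group, and let $\psi:H_1\to E$ and $\pi:E\to G$ satisfy $\pi\psi=\mathrm{id}$. Then there is $\tilde\psi:H\to E$ with $\pi\tilde\psi=\mathrm{id}$, such that $\psi(H_1)$ lies in the group generated by $\tilde\psi(H)$ and the roots of the images of non frozen elements. In the based case, $\Gamma_S\le H_1$ and $\tilde\psi=\psi$ on $\Gamma_S$.
\end{lemma}

\begin{proof}
We may assume that all edge groups in $(\dagger)$ are non trivial, and that the base vertex is the one fixed by $G_{\ell-1}$. All edges at an outer vertex have the same group. Let $H^\circ$ be obtained by shrinking each outer vertex group to this edge group, and $\hat H$ by enlarging it to $\Q$. Let $j:\hat H\to G$ be the natural map.

The stabilizer in $G$ of an outer vertex is transitive on the adjacent edges. So there is a product $\theta$ of Dehn twists of $\hat H$ after which, at each outer vertex, all edges of the tree of $H^\circ$ map to the same edge of $T_\ell$. It is the identity on the base vertex group. All inner vertices then map to the base vertex, so $H_1=j\theta(H^\circ)$ lies in $G_{\ell-1}$. The edge groups are non frozen, so $\cl(H_1)=\cl(j\hat H)=\cl(H)$.

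By $(\dagger)$, the group $H^\circ$ is generated by $b_1$ stable letters, the seeds at inner vertices, and one edge group for each outer vertex which carries a seed. A seed $X^+$ contributes only $X$. This gives the required system.

Given $\psi$, the map $\psi j\theta$ on $H^\circ$ extends uniquely to a map $\chi$ on $\hat H$. Put $\tilde\psi=\chi\theta^{-1}$. Its restriction to $H$ determines it, and hence determines $\psi$. Taking $E=\Q$ gives $\beta(H_1)\le\beta(H)$. If $\pi\psi=\mathrm{id}$, then $\pi\chi=j\theta$, so $\pi\tilde\psi=j$. Finally, $\psi(H_1)\le\tilde\psi(\hat H)$.
\end{proof}

\begin{lemma}\label{LevelOne}
Suppose that $H\le G_1$ is generated by a system over $S$ of weight $n$, and has no free edge in $T_1$. Then $H$ is abelian or lies in a conjugate of some $\Gamma_{S'}$, where $|S'\setminus S|$ is bounded in terms of $n$.
\end{lemma}

\begin{proof}
We may assume that $H$ is not elliptic. Consider the finite quotient graph of its core. Its edge groups are infinite cyclic, so its inner vertex groups $X_v$ are non abelian free groups. Counting homomorphisms to $\Q$ gives
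$$n\ge\beta(H)\ge1+\sum_v(\beta(X_v)-1)\qquad\text{and}\qquad n\ge b_1.$$
This bounds the number of inner vertices, and the number of outer vertices which are not leaves.

At an outer leaf, the edge group is a proper subgroup. Consider the outer leaves with type outside $S$, and kill all other vertex groups and all stable letters. The quotient is a free product with one non trivial factor for each of these leaves. It is generated by at most $n$ locally cyclic groups, so it has at most $n$ factors by the theorems of Kurosh and Grushko.
\end{proof}

\subsection{The induction}

\begin{prop}\label{Types}
Suppose that $H$ is generated by a system over $S$ of weight at most $n$, and that $\beta(H)\le d$. Then $|S(\cl H)\setminus S|$ is bounded in terms of $d$ and $n$.
\end{prop}

\begin{proof}
We use induction on $d$, for all $n$ at once. The case $d=0$ is trivial.

\medskip\noindent\textbf{1. Reduction to weight $d$.} Apply Lemma \ref{Untwist} as long as possible. We reach a group $H'\le G_{\ell'}$ which has a free edge in $T_{\ell'}$, or else $\ell'=1$. Write $H'=Z*H^1*\cdots*H^q$, where $Z$ is free and the $H^i$ are island groups, and put $K^i=\cl(H^i)$.

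If there is a free edge, then $\beta(H^i)<d$ and the induction hypothesis applies. Otherwise Lemma \ref{LevelOne} applies. In both cases, all the $S(K^i)$ lie in a set $S'$ with $|S'\setminus S|$ bounded.

The abstract group $Z*K^1*\cdots*K^q$ is a completion of a free product of clusters and cyclic groups, and the values of $\beta$ on these factors add up to at most $d$. If there are non abelian clusters, replace one of them by a conjugate of $\Gamma_{S'}$ which contains it. Replace each of the others by an element which conjugates it into that conjugate. By Lemma \ref{Hopf}, this yields a system over $S'$ of weight at most $d$, whose closure contains $H$. Its weight is less than $d$ unless
\begin{itemize}
\item[$(\ddagger)$] the values of $\beta$ add up to $d$, at most one of the clusters is non abelian, and this cluster has $\beta=2$.
\end{itemize}

It thus suffices to treat systems of weight $d$. We treat based systems first, and then the others by the same argument. We will apply Step 1 to groups with the same closure as $H$, generated by systems over $S$ of weight at most $d+1$. If $(\ddagger)$ ever fails, we conclude by induction. If a non abelian cluster appears when the system is not based, we conclude by the based case. So assume that neither happens.

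\medskip\noindent\textbf{2. No new type appears.} Let $H\le G_\ell$ be generated by a system over $S$ of weight $d$. Let $H_0$ be either $H$ or $\langle H,v\rangle$, where $v\in G_\ell$ is a root of a non frozen element of $H$. Then $\beta(H_0)\le d$. Apply Step 1 to $H_0$. We claim that the $K^i$ are plain over $S$.

Only the based case needs proof. Let $X$ be the non abelian cluster, so that $\Gamma_S\le X\le\Gamma_\W$. Let $E=(\Gamma*\F_{d-2})^\Q$. Define $\psi:Z*K^1*\cdots*K^q\to E$ to be the inclusion on $X$, and to embed the $d-2$ abelian factors in the centralizers of the $d-2$ free generators. Its image generates $E$ as a $\Q$-group. There is $\pi:E\to G$ such that $\pi\psi$ is the natural map. Lemma \ref{Untwist}, applied repeatedly, gives $\tilde\psi:H_0\to E$.

The group $H_0$ is obtained from $\Gamma_S$ and $d-2$ abelian subgroups by adjoining roots of non frozen elements. Choose a non trivial element in each of these abelian subgroups, and call the tuple $z$. Then $\Gamma$ and $\tilde\psi(z)$ generate $E$ as a $\Q$-group, so they do so freely by Lemma \ref{Hopf}.

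Put $N=\cl(\Gamma_S,\tilde\psi(z))\le E$. By Lemma \ref{Plus}, $N\cap\Gamma_\W=\Gamma_S$. On the other hand, $N$ contains the centralizers of the elements of $\tilde\psi(z)$, and an element of $E$ with non frozen image under $\pi$ is itself non frozen. So $N$ contains $\tilde\psi(H_0)$, then $\psi(H')$, and then the $\psi(K^i)$. Hence $X=\Gamma_S$, as claimed.

A basis of $Z$ and the groups $K^i\cap G_{\ell'}$ therefore form a system over $S$ of weight $d$. It generates a group $\bar H_0\ge H'$ with the same closure. Each $K^i\cap G_{\ell'}$ is a single island group, since by Remark \ref{Full} a proper factor containing $H^i$ would give a smaller full subgroup. So every free edge of $\bar H_0$ in $T_{\ell'}$ is a translate of a free edge of $H'$.

\medskip\noindent\textbf{3. A minimal system.} Consider the groups $H\le G_\ell$ which are generated by a system over $S$ of weight $d$ and have the given closure up to conjugacy. Choose one with $\ell$ minimal, and then with the least number $\nu(H)$ of orbits of free edges in $T_\ell$.

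Apply Step 2 with $H_0=H$. By minimality, $\ell'=\ell$ and $H'=H$. Also the free edges of $H$ remain free for $\bar H_0$, and no two orbits merge. So no fold occurs when the islands of the $H^i$ are enlarged to those of the $K^i\cap G_\ell$. After replacing $H$ by $\bar H_0$, we may thus assume that the island groups of $H$ are the conjugates of the $K^i\cap G_\ell$.

Suppose that the centralizer in $G_\ell$ of some non frozen $x\in H$ is not contained in $H$. Then $x$ lies in no island group. So it is hyperbolic with a free edge $e$ on its axis, and it has a root $v\in G_\ell\setminus H$. The core of $H_0=\langle H,v\rangle$ is covered by translates of the core of $H$. Either $e$ acquires a non trivial stabilizer in $H_0$, or $e$ and $ve$ lie in two orbits of free edges which merge. Hence $\nu(H_0)<\nu(H)$. Then $\bar H_0$ has lower level or smaller $\nu$ than $H$, a contradiction.

So Lemma \ref{Plus} applies to $H$. The clusters of $\cl(H)$ are therefore conjugate to those of the $K^i$, and $S(\cl H)\subseteq S$.
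\end{proof}

\begin{proof}[Proof of Proposition \ref{PropA}]
Start with $\Gamma_S$ and the list of centralizers of the non trivial entries of $z$, and let $K$ be their closure. By Proposition \ref{Types}, $|S(K)\setminus S|$ is bounded. Apply the arguments of Steps 1 and 2 directly to a Kurosh decomposition of $K$, with $d$ equal to the length of the list plus $2$.

If $(\ddagger)$ fails, then $K$ lies in the closure of $\Gamma_{S(K)}$ and a shorter list of maximal abelian subgroups. We start again with these.

If $(\ddagger)$ holds, then $K$ is plain over $S$. The frozen members of the list are pairwise non conjugate abelian clusters, since they are independent in the abelianization of $E$. If all abelian clusters are maximal abelian in $G$, then $K$ is admissible. Otherwise, we start again with $\Gamma_S$ and the centralizers of the abelian factors of $K$. The new list has the same length and more frozen members.

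After boundedly many rounds, we reach an admissible $K$. If its rank is less than $n$, we are done. Otherwise $K\cong P(S,n)$, and $K$ is obtained from $\Gamma$ and $z$ by adjoining roots. By Lemma \ref{Hopf}, an automorphism of $(\Gamma*\F_n)^\Q$ fixes $\Gamma$ and sends the free generators to $z$. The image of $P(S,n)$ under this automorphism is $\cl(\Gamma_S,z)$, computed in $(\Gamma*\F_n)^\Q$. This group lies in $K$ and is closed under roots in $K$, so it equals $K$. Thus $z$ is a basis over $S$.
\end{proof}

\section{From overlaps to free factors}\label{OverlapSec}

This section proves Proposition \ref{PropB}. A \emph{bounded extension} of an admissible subgroup $C$ is an admissible overgroup whose size is bounded in terms of the size of $C$ and of the numerical parameters under discussion. By Proposition \ref{PropA}, we obtain one by adding boundedly many elements or blocks of bounded size.

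We first show that a long overlap between two translates of the core of $C$ is accounted for by a bounded extension. We then show that, after a bounded extension, the longest top level arc of any block $B$ is long in this sense. Finally we split $B$ along that arc and use induction.

The core, arcs and complete edges of a coset $gC$ are the $g$-translates of those of $C$.

\subsection{Long overlaps}

\begin{lemma}\label{Overlap}
For every admissible $C$ and every $c\ge1$, there is a bounded extension $C'$ with the following property. Suppose that a non degenerate segment $\sigma$ lies in the cores of two cosets $x,y\in G/C$, and that all arcs of $x$ or $y$ with an edge in $\sigma$ have length at most $c|\sigma|$. Then $xC'=yC'$.
\end{lemma}

\begin{proof}
Order representatives $\alpha_1,\dots,\alpha_N$ of the orbits of arcs by level, and within each level by length. We use induction on $i$, for all $c$ at once, under an extra assumption: the arcs with an edge in $\sigma$, and all arcs of lower level than $\sigma$, belong to the first $i$ orbits.

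Suppose first that all edges of $\sigma$ are complete for both cosets. At level $1$, both stabilizers then contain a common frozen maximal abelian subgroup. The group $C$ has boundedly many conjugacy classes of these, and they are self-normalizing. So it suffices to add a conjugating element for each pair of classes which are conjugate in $G$.

At a higher level, the stabilizer of an edge of $\sigma$ fixes both cosets, and its axis one level below lies in both cores. Replace $\sigma$ by a very long segment of this axis, and repeat. This settles the case $i=0$. It also lets us assume that $\sigma$ has the same level as $\alpha_i$.

The \emph{middle} of a segment of length $L$ is what remains after removing $\lfloor L/3\rfloor$ edges at each end. If no arc of the $i$-th orbit has an edge in the middle of $\sigma$, apply the induction hypothesis to the middle, with constant $3c$.

Otherwise, after translating and possibly exchanging $x$ and $y$, we have $x=C$, and $\sigma$ shares at least $|\alpha_i|/3c$ edges with $\alpha_i$. Then $\sigma$ contains a member $\tau$ of a fixed bounded list of subsegments of $\alpha_i$, each of length at least $|\alpha_i|/12c$. Fix $\tau$. The possible cosets $y$ are of two kinds.

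Consider those for which no arc of the $i$-th orbit has an edge in the middle of $\tau$. By induction, they all lie in one coset of a bounded extension. We add a representative of this coset.

The others have the form $y=gC$, where $g\alpha_i$ shares at least $|\alpha_i|/36c$ edges with $\tau$. It suffices to show that these elements $g$ lie in boundedly many cosets of cyclic groups. If $|\alpha_i|$ is bounded, this holds because edge stabilizers are cyclic.

If $|\alpha_i|$ is large, then $g$ maps one of boundedly many long subsegments $\rho$ of $\alpha_i$ into $\tau$. Sort the elements $g$ according to $\rho$, the orientation of $g\rho$, and its position up to $|\rho|/10$. There are boundedly many classes. Within one class, the quotients $gg_0^{-1}$ shift $g_0\rho$ along $\tau$ by at most $|\rho|/10$. Their commutators fix a segment of length $3$, and so are trivial. Hence these quotients lie in one hyperbolic cyclic group.
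\end{proof}

\subsection{Intersections with blocks}

\begin{lemma}\label{Level}
For every admissible $C$ and every $r$, there is a bounded extension $C_1$ with the following property. If $B$ is a block of size at most $r$ and height $\ell$, then $B\cap C\le\cl(B_p\cap C_1)$ for some component $p$ of $\T_\ell$.
\end{lemma}

\begin{proof}
For each orbit of arcs of $C$ of level at least $2$, fix a representative $\alpha$ and a generator $w_\alpha$ of the stabilizer in $G$ of one of its edges. Among the blocks of size at most $r$ which contain $w_\alpha$, choose one of least height, and call it $B_\alpha$. Let $C'$ be a bounded extension containing all the $B_\alpha$.

Suppose $B\cap C\ne1$. We claim that $(B\cap C')_p\ne1$ for some component $p$ of $\T_\ell$. This is clear if $B\cap C$ has height at most $\ell$. Otherwise, $B\cap C$ has a free edge above level $\ell$. The axis through this edge is complete for $B$, so it contains an arc of $C$. After conjugating by an element of $C$, we get $w_\alpha\in B$ for some $\alpha$. Then $B\cap B_\alpha$ is non trivial and has height at most $\ell$, and the claim follows from Remark \ref{Full}.

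Up to the action of $C'$, a component with non trivial stabilizer is preserved by one of the factors of a fixed Kurosh decomposition of $C'$, and contains the component in which that factor was found. So after conjugating we may assume that $p=gT_\ell$, where $g$ belongs to a bounded list which does not depend on $\ell$.

Fix $g$, and let $\mathcal B_\ell$ be the set of blocks $B$ of size at most $r$ with $B=\cl(B\cap gG_\ell g^{-1})$. These sets increase with $\ell$. Let $\Phi_\ell$ be the smallest free factor of $C'$ which contains $B\cap C'$ for all $B\in\mathcal B_\ell$. It exists by Lemma \ref{Inter}.

A chain of free factors of $C'$ has length at most $\beta(C')$. So we can select at most $\beta(C')$ blocks such that, for every $\ell$, those which belong to $\mathcal B_\ell$ already determine $\Phi_\ell$. Let $C_1$ contain $C'$ and the selected blocks, for all $g$ in the list.

The group $Y=\cl((C_1)_p)$ is a free factor of $C_1$ of height at most $\ell$, and it contains the selected members of $\mathcal B_\ell$. By Lemma \ref{Inter}, $Y\cap C'\ge\Phi_\ell$. Hence $B\cap C'\le B\cap Y$. By Remark \ref{Full}, $B\cap Y=\cl((B\cap Y)_p)$.
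\end{proof}

\begin{lemma}\label{Edge}
With $C_1$ as in Lemma \ref{Level}, there are bounded extensions $C_1\le C_2\le C_3$ such that the following holds for every block $B$ of size at most $r$ and height $\ell$.
\begin{enumerate}
\item If $B$ has a free edge, then it has a free edge $e$ of level $\ell$ such that all cosets $x\in G/C_1$ for which $e$ lies in the core of $\Stab_B(x)$ are contained in one coset of $C_3$.
\item If $B$ has no free edge, $x\in G/C$ and $\Stab_B(x)\ne1$, then $\Stab_B(xC_2)$ contains a frozen element.
\end{enumerate}
\end{lemma}

\begin{proof}
The \emph{volume} of a block at a given level is the number of orbits of its core edges which are not complete. Let $N$ be the number of orbits of arcs of $C_1$. For each representative $\alpha$, consider the blocks of size at most $r$ whose core contains $\alpha$. If there are any, choose one of least volume at the level of $\alpha$. Let $C_2$ contain $C_1$ and these blocks.

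Let $V$ be the volume of $B$ at level $\ell$, and consider an axis of level $\ell$ of an element of $\Stab_B(x)$, where $x\in G/C_1$. It consists of complete edges and whole arcs of $x$, and these arcs lie in the core of $B$. By our minimal choices, the edges of the axis which are not complete for $xC_2$ fall into at most $NV$ orbits of the stabilizer of $xC_2$. So every arc of $xC_2$ on this axis has length at most $NV$.

For the first claim, let $\varepsilon$ be a longest free arc of $B$ at level $\ell$, and let $e$ be one of its edges. An axis through $e$ contains $\varepsilon$. By Lemma \ref{Arcs}, $NV\le c|\varepsilon|$ for a bounded $c$. Let $C_3$ be given by Lemma \ref{Overlap} for $C_2$ and $c$.

For the second claim, we have $\ell=1$ and $V=0$. By Lemma \ref{Level}, some non trivial element of $\Stab_B(xC_1)$ preserves a component of $\T_1$. If it is elliptic, it is frozen. Otherwise its axis is complete both for $B$ and for $xC_2$, and the stabilizer of any of its edges will do.
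\end{proof}

\subsection{Proof of Proposition \ref{PropB}}

Let $B$ be a block, let $x_1,\dots,x_k\in G/C$, and let $E\ge C$. A decomposition $B=J_1\fp\cdots\fp J_q$, in which trivial factors are allowed, is \emph{$E$-adapted} to the $x_i$ if the following holds. After replacing each $x_i$ by a translate under $B$, we can assign it to a factor in such a way that
\begin{itemize}
\item $\Stab_B(x_i)$ lies in the factor to which $x_i$ is assigned;
\item the cosets assigned to a factor lie in a single coset of $E$, which is fixed by that factor.
\end{itemize}
An adapted decomposition remains adapted when $E$ is enlarged.

\begin{prop}\label{Adapted}
Given an admissible $C$ and numbers $r,k$, there are a bounded extension $C^+$ and a bounded number $s$ with the following property. For every block $B$ of size at most $r$ and all $x_1,\dots,x_k\in G/C$, there is a set $R$ with $|R|\le s$ such that $B$ has a $\cl_R(C^+)$-adapted decomposition.
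\end{prop}

\begin{proof}
We use induction on an upper bound for $\beta(B)$, for all $C$ and $k$ at once. Let $C_1,C_2,C_3$ be as above. We always take $R\supseteq R(B)$, and write $E=\cl_R(C^+)$. The stabilizer in $B$ of any coset of $E$ is then closed under roots in $B$. Cosets with trivial stabilizer can be assigned to trivial factors, so we ignore them.

\medskip\noindent\textbf{1. Blocks without free edges.} After conjugation, $B$ is $\cl(\Gamma_S)$ or $w^\Q$ with $w\in\W$. Put in $C^+$ the group $C_2$ and, for each conjugacy class of its abelian clusters, an element which conjugates a representative to some $w^\Q$ with $w\in\W$.

By Lemma \ref{Edge}, we may translate $x_i=gC$ so that $gC_2g^{-1}$ meets some such $w^\Q$ non trivially. By malnormality, $g\in w^\Q C^+$. Add $w$ to $R$. Then all the $x_i$ lie in $E$, and $B\le E$. So the decomposition with one factor is adapted.

\medskip\noindent\textbf{2. Splitting along a free edge.} Otherwise, let $e$ and $y\in G/C_3$ be the edge and the coset given by Lemma \ref{Edge}. Let $p$ be the component containing $e$, so that $B=\cl(B_p)$. Collapse all edges of $p$ outside the orbit of $e$. We get a $B_p$-tree $\mathcal T$ with trivial edge stabilizers. Accordingly $B=B_1\fp B_2$ or $B=B_1\fp t^\Q$, where the $B_j$ are the closures of the vertex groups. They are blocks with smaller $\beta$.

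By Lemma \ref{Level}, we may translate $x_i$ so that $\Stab_B(x_i)\le\cl(I_i)$, where $I_i=\Stab_{B_p}(x_iC_1)$. If $I_i$ is elliptic in $\mathcal T$, translate further so that $I_i\le B_j$ for some $j$, and put $x_iC_3$ on a list of cosets for $B_j$.

If $I_i$ is not elliptic, translate so that its minimal subtree in $\mathcal T$ contains $e$. Then $x_i\subseteq y$. If $be$ is another edge of this subtree, then also $b^{-1}x_i\subseteq y$, so $b$ fixes $y$. Let $\Lambda\le\Stab_{B_p}(y)$ be the stabilizer of the component containing $e$ of the union of the edges $be$ with $by=y$. Then $I_i\le\Lambda$.

It remains to find a decomposition which is adapted to the listed cosets and has a factor $J\ge\Lambda$ fixing $yE$, with all cosets assigned to $J$ contained in $yE$. The remaining $x_i$ can then be assigned to $J$.

\medskip\noindent\textbf{3. The case $B=B_1\fp B_2$.} Here $\Lambda$ is generated by the stabilizers of $y$ in the two vertex groups. Add $y$ to both lists, and apply the induction hypothesis, for $C_3$, to $B_1$ and $B_2$. Conjugate the two decompositions so that $y$ is not translated. Let $J'$ and $J''$ be the factors to which $y$ is assigned. Merging them into $J=J'\fp J''$ gives the required decomposition.

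\medskip\noindent\textbf{4. The case $B=B_1\fp t^\Q$.} Let $e$ join the vertex $v$ to $tv$, and put $y'=t^{-1}y$. Add $y$ and $y'$ to the list, and apply the induction hypothesis to $B_1$. Again we may assume that $y$ is not translated. Let $J'$ be its factor.

Suppose that $y'$ lies in the orbit of $y$ under the stabilizer of $v$ in $B_p$. We can then choose $t$ so that $ty=y$. The group $\Lambda$ is generated by $t$ and the stabilizer of $y$ in the vertex group, and we take $J=J'\fp t^\Q$.

Otherwise, $\Lambda$ lies in the group generated by $\Stab_{B_1}(y)$ and $t\Stab_{B_1}(y')t^{-1}$. Replacing $t$ by $tb$, with $b\in B_1$, translates $y'$ without changing this group. So we may assume that $y'$ is not translated either. Let $J''$ be its factor.

If $J''=J'$, then $yE=y'E$, so $t$ fixes $yE$. We again take $J=J'\fp t^\Q$. If $J''$ is a different factor, then $tJ''t^{-1}$ fixes $yE$. We replace $J'$ and $J''$ by $J=J'\fp tJ''t^{-1}$, translate by $t$ the cosets assigned to $J''$, and keep $t^\Q$ as a separate factor.
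\end{proof}

\begin{proof}[Proof of Proposition \ref{PropB}]
Apply Proposition \ref{Adapted} to $B$ and the single coset $C$, whose stabilizer in $B$ is $C$. We get $b\in B$ and a free factor $J$ which contains $bCb^{-1}$ and fixes $bE$. Then $B_0=b^{-1}Jb$ is a free factor of $B$, and $C\le B_0\le E=\cl_R(C^+)$.
\end{proof}

\begin{thebibliography}{KWM05}
\bibitem[Bau60]{Bau} G. Baumslag, \emph{Some aspects of groups with unique roots}, Acta Math. 104 (1960), 217--303.
\bibitem[CK90]{CK} C. C. Chang and H. J. Keisler, \emph{Model theory}, 3rd ed., North-Holland, 1990.
\bibitem[DV96]{DV} W. Dicks and E. Ventura, \emph{The group fixed by a family of injective endomorphisms of a free group}, Contemp. Math. 195, Amer. Math. Soc., 1996.
\bibitem[Dun98]{Dun} M. J. Dunwoody, \emph{Folding sequences}, Geom. Topol. Monogr. 1 (1998), 139--158.
\bibitem[EM02]{EM} P. Eklof and A. Mekler, \emph{Almost free modules}, revised ed., North-Holland, 2002.
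\bibitem[Jai24]{Jai} A. Jaikin-Zapirain, \emph{Free $\Q$-groups are residually torsion-free nilpotent}, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024); arXiv:2212.00402.
\bibitem[KWM05]{KWM} I. Kapovich, R. Weidmann and A. Myasnikov, \emph{Foldings, graphs of groups and the membership problem}, Internat. J. Algebra Comput. 15 (2005), 95--128.
\bibitem[KM98]{KM98} O. Kharlampovich and A. Myasnikov, \emph{Equations in a free $\Q$-group}, Trans. Amer. Math. Soc. 350 (1998), 947--974.
\bibitem[KM06]{KM06} O. Kharlampovich and A. Myasnikov, \emph{Elementary theory of free non-abelian groups}, J. Algebra 302 (2006), 451--552.
\bibitem[Mer66]{Mer} Yu. I. Merzlyakov, \emph{Positive formulae on free groups}, Algebra i Logika 5 (1966), no. 4, 25--42.
\bibitem[MVW07]{MVW} A. Miasnikov, E. Ventura and P. Weil, \emph{Algebraic extensions in free groups}, in Geometric group theory, Birkh\"auser, 2007, 225--253.
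\bibitem[MR96]{MR} A. Myasnikov and V. Remeslennikov, \emph{Exponential groups 2: extensions of centralizers and tensor completion of CSA-groups}, Internat. J. Algebra Comput. 6 (1996), 687--711.
\bibitem[Per11]{Per} C. Perin, \emph{Elementary embeddings in torsion-free hyperbolic groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011), 631--681.
\bibitem[Sel05]{Sel3} Z. Sela, \emph{Diophantine geometry over groups III: rigid and solid solutions}, Israel J. Math. 147 (2005), 1--73.
\bibitem[Sel06]{Sel6} Z. Sela, \emph{Diophantine geometry over groups VI: the elementary theory of a free group}, Geom. Funct. Anal. 16 (2006), 707--730.
\bibitem[Sel09]{Sel7} Z. Sela, \emph{Diophantine geometry over groups VII: the elementary theory of a hyperbolic group}, Proc. Lond. Math. Soc. 99 (2009), 217--273.
\bibitem[Ser80]{Ser} J.-P. Serre, \emph{Trees}, Springer, 1980.
\bibitem[Sta83]{Sta} J. Stallings, \emph{Topology of finite graphs}, Invent. Math. 71 (1983), 551--565.
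\bibitem[Tak51]{Tak} M. Takahasi, \emph{Note on chain conditions in free groups}, Osaka Math. J. 3 (1951), 221--225.
\end{thebibliography}

\end{document}
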